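\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Clusters with a toroidal bubble]{Local minimality via second variation for soap bubble clusters with a toroidal bubble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Almgren asked whether a stable cluster of soap bubbles in $\R^3$ can contain a bubble that is topologically a torus. We prove that it can. We exhibit such a cluster with seven bubbles and show that it minimizes area among all $L^1$-close clusters with the same volumes. A second example is a strict local minimizer up to isometries. Moreover, every compact connected smooth domain of $\R^3$ is homeomorphic to a bubble of some locally minimizing cluster. The proofs rest on a quantitative second order minimality criterion for clusters with spherical faces, which allows for non-integrable Jacobi fields.
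\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the shape that one bubble can take in a stable soap bubble cluster. A \emph{cluster} is a partition $E=(E_0,\dots,E_N)$ of $\R^3$ into sets of locally finite perimeter, called chambers. The \emph{bubbles} $E_1,\dots,E_N$ have finite positive volume and $E_0$ is the exterior. The area of a cluster and the distance between two clusters are
\[
P(E)=\frac12\sum_{i=0}^N P(E_i),\qquad d(E,G)=\frac12\sum_{i=0}^N|E_i\triangle G_i| .
\]
A cluster in equilibrium is \emph{stable} if the second variation of area is non-negative under the volume constraints. It is a \emph{local minimizer} if $P(G)\ge P(E)$ for all clusters $G$ with the same volumes and $d(E,G)$ small. The second notion is stronger, and it allows competitors of any topology.

The first of the open problems collected by Sullivan and Morgan \cite{SM} is a question of Almgren: is there a stable cluster in $\R^3$ in which some bubble is topologically a torus? A single stable bubble is round \cite{BdC}, and the instability of double bubbles with toroidal components is the heart of the double bubble theorem \cite{HMRR}. Milman and Neeman \cite{MN} recall the question. They restrict the topology of stable clusters with a plane of symmetry and at most three bubbles, and they also consider rings of spherical bubbles. Milman and Xu \cite{MX} prove stability for M\"obius images of regular flat Voronoi partitions of $\mathbb S^3$, but all these bubbles are topological balls. So are the standard bubbles, whose minimality is the subject of \cite{HMRR,MN,Sul}. Numerical examples with bubbles of higher genus have been reported by Delbary \cite{De}. We know of no example for which stability has been proved.

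Our main result answers Almgren's question.

\begin{theorem}\label{main}
There are stable, locally minimizing clusters in $\R^3$, with connected chambers, of each of the following kinds.
\begin{enumerate}
\item[(i)] A rotationally symmetric cluster of seven bubbles, one of which is a solid torus.
\item[(ii)] For any compact connected smooth domain $D\subset\R^3$, a cluster with a bubble whose closure is homeomorphic to $D$.
\item[(iii)] A cluster $E$ with a solid torus bubble which is a strict local minimizer: if $G$ has the same volumes, $d(E,G)$ is small and $P(G)\le P(E)$, then $G$ is congruent to $E$.
\end{enumerate}
\end{theorem}

By (ii), handlebodies of every genus and all knot exteriors occur as bubbles. We make no claim about global minimizers.

The examples are \emph{round}: their faces are pieces of spheres or flat discs, and they meet in threes at $120^\circ$ along disjoint circles (Definition \ref{round}). Let $M$ be a face with unit normal $\nu$ and curvature $k$, so that $D\nu=k\,\mathrm{Id}$. Let $\gamma\subset\partial M$ be a circle with centre $o$ and radius $\rho$. Write $e=(x-o)/\rho$, and let $\eta$ be the outer conormal of $M$. There are a unique unit vector $u=u_{M,\gamma}$ along the axis of $\gamma$ and a unique $\theta=\theta_{M,\gamma}\in(-\pi,\pi)$ such that on $\gamma$
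\begin{equation}\label{frame}
\eta=\cos\theta\,e-\sin\theta\,u,\qquad \nu=\sin\theta\,e+\cos\theta\,u,\qquad k=\frac{\sin\theta}{\rho}.
\end{equation}
For $w\in H^1(M)$ and numbers $t=(t_\gamma)$, one for each boundary circle, set
\begin{equation}\label{RM}
R_M(w,t)=\int_M\big(|\nabla w|^2-2k^2w^2\big)+\sum_{\gamma\subset\partial M}\frac1\rho\int_\gamma\big(2t_\gamma w-(w^2+t_\gamma^2)\cos\theta\big).
\end{equation}
We call the pair $(w,t)$ \emph{admissible} if $\int_Mw=\sum_\gamma\pi\rho^2t_\gamma$. We call it \emph{trivial} if $w=b\cdot\nu$ and $t_\gamma=b\cdot u_{M,\gamma}$ for some $b\in\R^3$. On a flat disc, trivial means instead that $w$ is affine and $t$ is its mean. The face $M$ is \emph{positive} if $R_M>0$ on all admissible pairs that are not trivial.

Round clusters can often be flexed like linkages, without changing area or volumes. In \eqref{alpha} we define a quantity $\alpha(G)\ge0$ that vanishes exactly on the small flexes of $E$. Theorem \ref{main} follows from the next criterion.

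\begin{theorem}\label{criterion}
Let $E$ be a round cluster all of whose faces are positive. Then $E$ is stable, and there are $c,\delta>0$ such that
\[
P(G)\ge P(E)+c\,\alpha(G)^2
\]
for every cluster $G$ with the same volumes as $E$ and $d(E,G)\le\delta$.
\end{theorem}

The strategy is that of Julin and Pisante \cite{JP}, who follow White \cite{Wh}, Cicalese and Leonardi \cite{CL}, and Acerbi, Fusco and Morini \cite{AFM}. The second variation, including its boundary terms, gives minimality among regular competitors. A penalization then replaces arbitrary competitors by $\Lambda$-minimizers, which are regular. For clusters, this scheme has given sharp stability inequalities for planar double bubbles \cite{CLM2}. See \cite{Zh} for double bubbles in higher dimensions, and \cite{FHLS} for local minimality by calibrations.

Two further ideas are needed here. First, we split the second variation into the forms $R_M$, one for each face. The numbers $t_\gamma$ distribute the volume constraints among the faces, so the topology of the bubbles plays no role. Second, the second variation is degenerate, as is familiar for planar chains of bubbles \cite{WCG}, and its kernel need not come from actual flexes. We therefore expand the area around configurations whose faces are exactly spherical but do not fit together. The gaps between them become additional variables, in which the energy is coercive.

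Section 2 fixes the notation and Section 3 collects the regularity theory. The second variation is computed in Section 4, where we also find the positive faces that we need. Section 5 proves minimality among $C^1$-close clusters, and Section 6 completes the proof of Theorem \ref{criterion}. The examples are constructed in Section 7.

\section{Preliminaries}

\begin{definition}\label{round}
A cluster $E$ is \emph{round} if its chambers are the connected components of $\R^3\setminus\Sigma$, where the film $\Sigma$ is a finite union of faces with the following properties.
\begin{itemize}
\item Each face is a closed flat disc, or a sphere from which finitely many open round caps with disjoint closures have been removed (possibly none).
\item Each face separates two different chambers, and faces meet only along common boundary circles.
\item The boundary circles are pairwise disjoint. Each belongs to exactly three faces, which meet there at $120^\circ$.
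\end{itemize}
\end{definition}

Fix a round cluster $E$, a normal $\nu$ on each face, and a unit vector $u_\gamma$ along the axis of each circle. Put $\sigma_{M,\gamma}=u_{M,\gamma}\cdot u_\gamma=\pm1$ if $\gamma\subset\partial M$, and $0$ otherwise. Put $s_{i,M}=1$ if $\nu$ points out of $E_i$ along $M$, $s_{i,M}=-1$ if it points into $E_i$, and $0$ otherwise.

Reversing $\nu$ replaces $(u,\theta)$ by $(-u,-\theta)$. When working at one circle we may therefore \emph{align} its three faces, that is, assume $u_{M,\gamma}=u_\gamma$ for all three. We then number them $M_j$, $j\in\mathbb Z/3$, so that $\theta_{j+1}=\theta_j+2\pi/3$ modulo $2\pi$. The normal $\nu_j$ points into the chamber between $M_j$ and $M_{j+1}$, and
\begin{equation}\label{three}
\sum_j\cos\theta_j=\sum_j\sin\theta_j=0,\qquad \nu_{j+1}-\nu_{j-1}=\sqrt3\,\eta_j .
\end{equation}

\begin{lemma}\label{cycles}
Numbers $(a_M)$ satisfy $\sum_M\sigma_{M,\gamma}a_M=0$ for all $\gamma$ if and only if $a_M=\sum_{i\ge1}\lambda_is_{i,M}$ for some $(\lambda_i)$. Numbers $(m_M)$ satisfy $\sum_Ms_{i,M}m_M=0$ for all $i\ge1$ if and only if $m_M=\sum_\gamma\sigma_{M,\gamma}x_\gamma$ for some $(x_\gamma)$.
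\end{lemma}

\begin{proof}
By Stokes' theorem, the first condition says that the measure $\sum_Ma_M\nu\,\mathcal H^2|_M$ is curl-free. Equivalently, it is the gradient of a function. Such a function is constant on each chamber, because chambers are connected, and we may take it to vanish on $E_0$. This proves the first statement. The second is its dual.
\end{proof}

By \eqref{frame} and \eqref{three}, there are thus pressures $\lambda_i$ with $2k_M=\sum_i\lambda_is_{i,M}$.

\subsection*{Area and volume}
Let $C^1(\Sigma)$ denote the continuous maps $\Sigma\to\R^3$ that are $C^1$ on each closed face. Let $H^1(\Sigma)$ denote the maps that are $H^1$ on each face and have equal traces on the circles. If $Y$ is close to $\id$ in $C^1(\Sigma)$, it extends to a bi-Lipschitz homeomorphism of $\R^3$ close to the identity. This defines a cluster $Y(E)$ with film $Y(\Sigma)$. Suppose $\beta=\|Y-\id\|_{C^1}+\|X\|_{C^1}$ is small and $\psi\in C_c^\infty(\R^3)$. The area formula for the homotopy $Y+\tau X$, $0\le\tau\le1$, gives
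\begin{gather}
d\big(Y(E),(Y+X)(E)\big)\le C\|X\|_{L^1(\Sigma)},\label{L1}\\
\int_{(Y+X)(E_i)}\psi-\int_{Y(E_i)}\psi=\sum_Ms_{i,M}\int_M\psi\,X\cdot\nu+O\big(\beta\|X\|_{L^1(\Sigma)}\big).\label{psi}
\end{gather}

Now let $Y$ be a $C^1$ map on a single face. Write $A_M(Y)$ for the area of its image and $\bar Y_\gamma$ for its mean on $\gamma$. Using a positive orthonormal frame on $M$ and the boundary orientation on $\gamma$, set
\[
V_M(Y)=\frac13\int_MY\cdot(\partial_1Y\times\partial_2Y)-\frac16\sum_{\gamma\subset\partial M}\bar Y_\gamma\cdot\int_\gamma Y\times dY,\qquad J_M=A_M-2k_MV_M .
\]
Thus $V_M(Y)$ is the signed volume enclosed by $Y(M)$ and the cones over the curves $Y(\gamma)$ with vertices $\bar Y_\gamma$. Both $V_M$ and $J_M$ are invariant under translations. For $Y\in C^1(\Sigma)$ close to $\id$, the cones cancel in sums over the faces of a bubble. Hence $G=Y(E)$ satisfies
\begin{equation}\label{sum}
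|G_i|=\sum_Ms_{i,M}V_M(Y),\qquad P(G)-\sum_i\lambda_i|G_i|=\sum_MJ_M(Y).
\end{equation}
The first variations at the identity are
\begin{equation}\label{first}
DV_M[W]=\int_MW\cdot\nu-\sum_\gamma\pi\rho^2\,\bar W_\gamma\cdot u,\qquad DJ_M[W]=\sum_\gamma\cos\theta\int_\gamma W\cdot e .
\end{equation}
The second formula follows from the first, from $DA_M[W]=\int_M2k\,W\cdot\nu+\int_{\partial M}W\cdot\eta$, and from \eqref{frame}.

By Stokes' theorem, $\int_\gamma W\times dW'$ is a bounded bilinear expression on $H^1(M)$. So the derivatives of $V_M$ and $J_M$ extend to $H^1$, and for $Y$ close to $\id$ in $C^1$,
\begin{equation}\label{taylor}
\begin{split}
|DV_M(Y)[W]-DV_M[W]|&\le C\|Y-\id\|_{C^1}\|W\|_{H^1},\\
|D^2J_M(Y)[W,W]-D^2J_M[W,W]|&\le C\|Y-\id\|_{C^1}\|W\|_{H^1}^2 .
\end{split}
\end{equation}
Derivatives written without a base point are taken at $\id$.

\subsection*{Flexes}
Let $p_M$ be the centre of a spherical face $M$. For each $\gamma\subset\partial M$ fix a smooth cut-off $\chi_{M,\gamma}$ on $M$ that equals $1$ near $\gamma$. We take the supports to be disjoint and not to cover $M$.

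A \emph{parameter} $a$ consists of vectors $y_\gamma\in\R^3$ and $\omega_\gamma\perp u_\gamma$ for each circle, and a vector $b_M\in\R^3$ for each spherical face. Let $\mathcal R(\omega)$ be the rotation generated by $x\mapsto\omega\times x$. Define rigid motions $g_\gamma$ and \emph{gaps} $\eps_{M,\gamma}(a)$ by
\[
g_\gamma(x)=o_\gamma+y_\gamma+\mathcal R(\omega_\gamma)(x-o_\gamma),\qquad \eps_{M,\gamma}(a)=g_\gamma(p_M)-p_M-b_M .
\]
On a spherical face put
\[
\Theta_{M,a}(x)=p_M+b_M+\mathcal R\Big(\sum_\gamma\chi_{M,\gamma}(x)\,\omega_\gamma\Big)(x-p_M).
\]
On a flat disc with boundary $\gamma$ put $\Theta_{M,a}=g_\gamma$ and $\eps_{M,\gamma}=0$.

For small $a$, the image of $\Theta_{M,a}$ is again a face, with the same curvature and with holes of the same sizes. Therefore
\begin{equation}\label{const}
A_M(\Theta_{M,a})\text{ and }V_M(\Theta_{M,a})\text{ do not depend on }a.
\end{equation}
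The maps
\[
Y_a=\Theta_{M,a}+\sum_\gamma\chi_{M,\gamma}\,\eps_{M,\gamma}(a)\quad\text{on }M
\]
agree with $g_\gamma$ near $\gamma$, so they define an element of $C^1(\Sigma)$. Set $E_a=Y_a(E)$. If all gaps vanish, $E_a$ is a round cluster with the area and volumes of $E$, and we call it a \emph{flex} of $E$. Fix any sufficiently small $a_0>0$ and define
\begin{equation}\label{alpha}
\alpha(G)=\min_{|a|\le a_0}\big(d(G,E_a)+|\eps(a)|\big).
\end{equation}
This function is $1$-Lipschitz with respect to $d$, and $\alpha(G)\le d(G,E)$.

Finally we linearize at $a=0$. Put $K_\gamma(x)=y_\gamma+\omega_\gamma\times(x-o_\gamma)$ and $\dot\eps_{M,\gamma}(a)=K_\gamma(p_M)-b_M$. The normal component of $\frac{d}{d\tau}Y_{\tau a}|_{\tau=0}$ is
\begin{equation}\label{fa}
\dot f_a=\Big(b_M+\sum_\gamma\chi_{M,\gamma}\dot\eps_{M,\gamma}(a)\Big)\cdot\nu
\end{equation}
on spherical faces, and $\dot f_a=K_\gamma\cdot\nu$ on flat discs.

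The linear map $a\mapsto\dot f_a$ is injective. Indeed, near $\gamma$ we have $\dot f_a=K_\gamma\cdot\nu$ on all three faces. If this vanishes, then $K_\gamma$ is tangent to $\gamma$, so $y_\gamma=\omega_\gamma=0$. Looking at the part of $M$ where all cut-offs vanish then gives $b_M=0$.

\section{Regularity of $\Lambda$-minimizing clusters}

\begin{definition}
A cluster $G$ is \emph{$(\Lambda,r_0)$-minimizing} if $P(G)\le P(G')+\Lambda\,d(G,G')$ whenever $G'$ differs from $G$ only in a compact subset of a ball of radius $r_0$.
\end{definition}

We use two known results. The first is a special case of the improved convergence theorem of Leonardi and Maggi \cite{LM}, which applies to all $C^{2,1}$ clusters in $\R^3$ with Plateau singularities.

\begin{theorem}\label{LM}
Let $E$ be round, and let $G_h$ be $(\Lambda,r_0)$-minimizing clusters with $d(G_h,E)\to0$. Then for large $h$ the film of $G_h$ is $Y_h(\Sigma)$, where $Y_h\to\id$ in $C^1(\Sigma)$.
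\end{theorem}

Each set $Y_h(E_i)$ is connected and misses the film, so it lies in one chamber of $G_h$. By $L^1$ convergence, $G_h=Y_h(E)$ for large $h$.

The second result is Almgren's volume-fixing lemma; see \cite[Appendix B]{CLM1} and \cite[Chapter 29]{Ma}.

\begin{lemma}\label{fix}
There are $\delta_0,r_0,C_0>0$, depending on $E$, with the following property. Suppose $d(G,E)\le\delta_0$, and $G'$ differs from $G$ only in a compact subset of a ball of radius $r_0$. Then some cluster $G''$ with the volumes of $G$ satisfies
\[
P(G'')\le P(G')+C_0P(G)\,d(G,G'),\qquad d(G'',G)\le\big(1+C_0P(G)\big)\,d(G,G').
\]
\end{lemma}

The next lemma is the analogue for clusters of \cite[Lemma 6.1]{JP}. Its proof uses the paired vector fields of Lawlor and Morgan \cite{LaM}.

\begin{lemma}\label{calib}
If $E$ is round, there is $\Lambda_0$ such that $P(E)\le P(G)+\Lambda_0\,d(E,G)$ for all clusters $G$ with the same number of bubbles.
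\end{lemma}

\begin{proof}
We construct compactly supported Lipschitz fields $\xi_0,\dots,\xi_N$ with two properties: $|\xi_i-\xi_l|\le1$ everywhere, and on any face between $E_i$ and $E_l$ the field $\xi_i-\xi_l$ is the normal pointing out of $E_i$. Both properties are preserved by convex combinations. By a partition of unity it is enough to work locally.

Away from $\Sigma$ take all fields to be zero. Near an interior point of a face of $E_i$, let $\xi_i$ be a unit extension of the outer normal, and let the other fields vanish.

Near a circle, align the faces and extend $e$ as the unit vector pointing away from the axis. Put $n(\theta)=\sin\theta\,e+\cos\theta\,u_\gamma$. On $M_j$ we have $\nu_j=n(\theta_j+\vartheta)$ for a smooth function $\vartheta$ vanishing on $\gamma$. Thus $\vartheta$ is Lipschitz on the union of the three faces, and it has a Lipschitz extension. The unit fields $n_j=n(\theta_j+\vartheta)$ sum to zero. Assign $(n_j-n_{j-1})/3$ to the chamber between $M_{j-1}$ and $M_j$, and zero to the remaining chambers. These fields have both properties.

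By the divergence theorem, $\sum_i\int_{G_i}\operatorname{div}\xi_i\le P(G)$, with equality for $G=E$. Subtracting proves the lemma.
\end{proof}

\section{Second variation formula}

A \emph{broken field} is a family $W=(W_M)$ of the form
\begin{equation}\label{broken}
W_M=X|_M+\sum_\gamma\chi_{M,\gamma}\,\eps_{M,\gamma},\qquad X\in H^1(\Sigma),\quad\eps_{M,\gamma}\in\R^3,
\end{equation}
with $\eps_{M,\gamma}=0$ on flat discs. On each circle the three traces of $W$ differ by constant vectors. We set
\[
Q(W)=\sum_MD^2J_M[W_M,W_M],\qquad V_i'(W)=\sum_Ms_{i,M}\,DV_M[W_M].
\]
For $\eps=0$ these are the usual second variation and the first variations of the volumes.

Note first that
\begin{equation}\label{null}
\text{trivial pairs are admissible and lie in the kernel of the bilinear form }R_M.
\end{equation}
Admissibility follows from $\int_M\nu=\sum\pi\rho^2u$. For the second claim use $\Delta(b\cdot\nu)=-2k^2\,b\cdot\nu$ and $\partial_\eta(b\cdot\nu)=k\,b\cdot\eta$. They show that the product of $(b\cdot\nu,b\cdot u)$ with any $(w,t)$ is
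\[
\sum_\gamma\frac1\rho\int_\gamma w\,\big(\sin\theta\,b\cdot\eta-\cos\theta\,b\cdot\nu+b\cdot u\big)+t_\gamma\big(b\cdot\nu-\cos\theta\,b\cdot u\big).
\]
By \eqref{frame}, the first bracket vanishes. The second is $\sin\theta\,b\cdot e$, which has mean zero. A linear function on a flat disc centred at the origin satisfies $\partial_\eta w=w/\rho$ and has mean zero, which covers the remaining case.

\begin{proposition}\label{formula}
Let $W$ be a broken field and let $(\tau_\gamma)$ be arbitrary numbers. Then
\[
Q(W)=\sum_MR_M(w_M,t_M),\qquad w_M=W_M\cdot\nu,\quad t_{M,\gamma}=\big(\bar W_{M,\gamma}+\tau_\gamma u_\gamma\big)\cdot u_{M,\gamma}.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1:} The right side does not depend on $\tau$. Align the faces at $\gamma$, and let $\zeta_\gamma$ be the mean of $X\cdot e$ on $\gamma$. The mean of $w_M$ on $\gamma$ is
\begin{equation}\label{mean}
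\bar w_M=\zeta_\gamma\sin\theta+(\bar W_{M,\gamma}\cdot u_\gamma)\cos\theta .
\end{equation}
So the terms containing $\tau_\gamma$ add up to $2\pi\sum_j(2\tau_\gamma\zeta_\gamma\sin\theta_j-\tau_\gamma^2\cos\theta_j)=0$. From now on $\tau=0$.

\textbf{Step 2:} The case $\eps=0$. The cluster is stationary by \eqref{first} and \eqref{three}. For a smooth field $X$ on $\R^3$, the classical second variation formula (\cite{HMRR,MN}; see also \cite[Section 1]{MX}) reads
\[
Q(X)=\sum_M\Big(\int_M\big(|\nabla w|^2-2k^2w^2\big)-\int_{\partial M}q\,w^2\Big),\qquad q_j=\frac{k_{j+1}-k_{j-1}}{\sqrt3},
\]
where $q$ is written for aligned faces. By \eqref{frame}, $q_j=\cos\theta_j/\rho$. The number $t_\gamma$ is the same for the three faces, and $\sum_jw_j=\sum_j\cos\theta_j=0$. Hence the terms of \eqref{RM} containing $t_\gamma$ cancel, and the claim follows for smooth $X$.

It extends to $H^1(\Sigma)$ by density. Indeed, any element of $H^1(\Sigma)$ can be approximated by smooth fields that near each circle depend only on the angle around its axis, and such fields extend smoothly to $\R^3$.

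\textbf{Step 3:} The general case. On one face, let $B_M(Z,W)$ be the difference between $D^2J_M[Z,W]$ and the $R_M$-product of $(Z\cdot\nu,\bar Z\cdot u)$ with $(W\cdot\nu,\bar W\cdot u)$. By bilinearity and Step 2, it suffices to show that $B_M(Z,W)=0$ for $Z=\chi_{M,\gamma}\,b$ with $b\in\R^3$, and for every $W\in H^1(M;\R^3)$.

The form $B_M$ is local: it vanishes if the two fields have disjoint supports and, on each circle, one of them is zero. Split $W=W'+W''$, where $W'$ is supported in the interior of $\{\chi_{M,\gamma}=1\}$ relative to $M$, and $W''$ vanishes near $\gamma$. By locality $B_M(Z,W')=B_M(b,W')$. This is zero by \eqref{null} and the translation invariance of $J_M$.

The supports of $Z$ and $W''$ intersect in a compact subset of the interior of $M$. By locality we may cut off both fields near $\partial M$. Then $B_M(Z,W'')=0$ by Step 2.
\end{proof}

\begin{proposition}\label{kernel}
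Assume that all faces are positive. Let $W$ be a broken field \eqref{broken} with $V_i'(W)=0$ for all $i\ge1$. Then $Q(W)\ge0$. If $Q(W)=0$, there is a parameter $a$ with $X\cdot\nu=\dot f_a$ and $\eps=-\dot\eps(a)$.
\end{proposition}

\begin{proof}
By Lemma \ref{cycles} we can choose $\tau$ so that $DV_M[W_M]=\sum_\gamma\sigma_{M,\gamma}\pi\rho^2\tau_\gamma$ for all $M$. By \eqref{first}, every pair $(w_M,t_M)$ in Proposition \ref{formula} is then admissible. Hence $Q(W)\ge0$.

Suppose $Q(W)=0$. Then all the pairs are trivial. Let $b_M$ be the corresponding vectors on the spherical faces. Fix $\gamma$ and align its faces. A trivial pair satisfies $\bar w_M=t_{M,\gamma}\cos\theta$. Comparing with \eqref{mean} gives $\zeta_\gamma\sin\theta_j=\tau_\gamma\cos\theta_j$ for all $j$, so $\zeta_\gamma=\tau_\gamma=0$.

On $\gamma$, the three functions $X\cdot\nu_j$ are trigonometric polynomials of degree at most one. The same is therefore true of $X\cdot e$ and $X\cdot u_\gamma$, and $X\cdot e$ has mean zero. Hence there are $y_\gamma$ and $\omega_\gamma\perp u_\gamma$ such that $K_\gamma$ has the same $e$- and $u_\gamma$-components as $X$ on $\gamma$.

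If $M$ is a flat disc, the affine functions $X\cdot\nu$ and $K_\gamma\cdot\nu$ agree on $\gamma$, hence on $M$. If $M$ is spherical, put $v=b_M-\eps_{M,\gamma}-K_\gamma(p_M)$. Since $K_\gamma\cdot\nu=K_\gamma(p_M)\cdot\nu$ on $M$, we have $v\cdot\nu=0$ on $\gamma$. Also
\[
(b_M-\eps_{M,\gamma})\cdot u_\gamma=\bar X_\gamma\cdot u_\gamma=y_\gamma\cdot u_\gamma=K_\gamma(p_M)\cdot u_\gamma ,
\]
so $v\cdot u_\gamma=0$. As $\sin\theta\ne0$, we get $v=0$, that is, $\eps_{M,\gamma}=-\dot\eps_{M,\gamma}(a)$. Finally $X\cdot\nu=(b_M-\sum_\gamma\chi_{M,\gamma}\eps_{M,\gamma})\cdot\nu=\dot f_a$ by \eqref{fa}.
\end{proof}

The next two lemmas supply all the positive faces used in Section 7.

\begin{lemma}\label{coaxial}
Spheres, spherical caps, flat discs, and spherical zones between two coaxial circles are positive.
\end{lemma}

\begin{proof}
For a sphere this follows by expanding in spherical harmonics. In the other cases let $s$ be arclength along a meridian, $\varphi$ the angle around the axis, and $r(s)$ the distance from the axis. Extend $\theta$ to all parallels by \eqref{frame}, with $\eta=\partial_s$. Then $r'=\cos\theta$, $\theta'=k$ and $kr=\sin\theta$. On a zone, the circle where $s$ is smallest has outer conormal $-\partial_s$, so its data in \eqref{frame} are $-u$ and $\pm\pi-\theta$.

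Write $w=f(s)+\tilde w$, where $\tilde w$ has mean zero on each parallel. By admissibility there is a function $t(s)$ with $(r^2t)'=2rf$ that equals $t_\gamma$ at the last circle. It equals $-t_\gamma$ at the first circle of a zone, and $r^2t$ vanishes at the pole of a cap or disc. Put $g=f-t\cos\theta$, so that $rt'=2g$. Direct differentiation gives
\begin{align*}
rf'^2-2k^2rf^2+\big(2tf-(f^2+t^2)\cos\theta\big)'&=\frac{((rg)')^2+3g^2}{r},\\
r\tilde w_s^2-2k^2r\tilde w^2-(\tilde w^2\cos\theta)_s&=r^3\Big(\frac{\tilde w}{r}\Big)_s^2-\frac{\tilde w^2}{r}.
\end{align*}
For smooth $w$ there is no boundary term at a pole, since there $t=f$, $\cos\theta=1$ and $\tilde w=0$. Integrating, we obtain
\[
R_M(w,t)=2\pi\int\frac{((rg)')^2+3g^2}{r}\,ds+\int_M\Big(r^2\Big(\frac{\tilde w}{r}\Big)_s^2+\frac{\tilde w_\varphi^2-\tilde w^2}{r^2}\Big).
\]
By Wirtinger's inequality, the contribution of every parallel is non-negative. By approximation, the formula holds with ``$\ge$'' for all $w\in H^1(M)$.

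If $R_M(w,t)=0$, then $g=0$, so $t$ is constant and $f=t\cos\theta$. Moreover $\tilde w=r(c_1\cos\varphi+c_2\sin\varphi)$ with constants $c_1,c_2$. These are exactly the trivial pairs.
\end{proof}

\begin{lemma}\label{holes}
Let $M$ be a positive spherical face and let $x_1,\dots,x_m$ be distinct interior points. The face obtained by removing sufficiently small caps centred at these points is positive.
\end{lemma}

\begin{proof}
Suppose not. Then there are faces $M_h$, whose new holes shrink to the points $x_j$, and non-trivial admissible pairs $(w_h,t_h)$ with $R_{M_h}(w_h,t_h)\le0$. Fix an open set $U\subset M$ away from the points $x_j$. By \eqref{null} we may subtract a trivial pair and assume $\int_Uw_h\nu=0$.

At a new circle of angular radius $\beta$ we have $\cos\theta=-\cos\beta$ and $\sin\beta=|k|\rho$. By Jensen's inequality, its term in \eqref{RM} is at least
\begin{equation}\label{hole}
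2\pi\Big(\ell^2\cos\beta-\frac{k^2\rho^2\bar w^2}{\cos\beta}\Big),\qquad \ell=t+\frac{\bar w}{\cos\beta},
\end{equation}
where $\bar w$ is the mean of $w_h$ on that circle. Normalize the pairs so that
\[
\|w_h\|_{H^1(M_h)}^2+\sum_{\text{old circles}}t^2+\sum_{\text{new circles}}\ell^2=1 .
\]
On the new circles $|\bar w|\le C|\log\rho|^{1/2}$, so $\rho\bar w\to0$ and $\rho^2t\to0$.

Extend $w_h$ across the new holes with bounded $H^1(M)$ norm. Along a subsequence, $w_h\rightharpoonup w$ and the old components of $t_h$ converge to some $t$. The pair $(w,t)$ is admissible for $M$. By \eqref{hole} and lower semicontinuity, $R_M(w,t)\le0$. So $(w,t)$ is trivial, and it vanishes because $\int_Uw\nu=0$.

It follows that $w_h\to0$ in $L^2(M)$ and in $L^2(\partial M)$. Then \eqref{hole} and the normalization give $\liminf R_{M_h}(w_h,t_h)\ge1$, a contradiction.
\end{proof}

\section{$C^1$-minimality}

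Throughout this section, $E$ is a round cluster with positive faces. Our aim is the following statement.

\begin{proposition}\label{smooth}
There is $c_1>0$ with the following property. If $Y_h\to\id$ in $C^1(\Sigma)$ and $G_h=Y_h(E)$ has the volumes of $E$, then $P(G_h)\ge P(E)+c_1\alpha(G_h)^2$ for all large $h$.
\end{proposition}

The second variation only controls normal displacements. We therefore need a parametrization whose tangential part is determined by the normal part; compare \cite{DGK,CLM1}. Let $\mathcal H$ be the space of families $f=(f_M)$ with $f_M\in H^1(M)$ and $\sum_M\sigma_{M,\gamma}f_M=0$ on every circle $\gamma$.

Near a circle, align the faces. On each of them use the coordinates $(s,\varphi)$, where $s$ is the distance from $\gamma$ and $\varphi$ is the angle around the axis. Put $\eta_j=-\partial_s$, and fix a cut-off $\chi(s)$ with small support and $\chi(0)=1$. Define
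\[
X_f=f_j\nu_j+\frac{\chi(s)}{\sqrt3}\,(f_{j+1}-f_{j-1})\,\eta_j\quad\text{on }M_j,
\]
where all three functions are evaluated at $(s,\varphi)$. Away from these collars put $X_f=f\nu$. By \eqref{three}, the three values on $\gamma$ agree. They give the unique vector in the meridian plane with normal components $f_j$. So $f\mapsto X_f$ is a linear map into $H^1(\Sigma)$, bounded for both the $H^1$ and the $C^1$ norms, and $X_f\cdot\nu=f$.

\begin{lemma}\label{param}
If $Y,Y'\in C^1(\Sigma)$ are close to $\id$, there is $f\in\mathcal H$, of class $C^1$ on each face, such that $(Y+X_f)(E)=Y'(E)$. Moreover $\|f\|_{C^1}\to0$ as $Y,Y'\to\id$ in $C^1(\Sigma)$.
\end{lemma}

\begin{proof}
Extend $Y'|_M$ to a slightly larger piece $\tilde M$ of its sphere or plane, keeping it $C^1$-close to the identity. Near $M$, the image of $\tilde M$ is the zero set of a function $D_M$ that is $C^1$-close to the signed distance from $\tilde M$. We solve
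\[
D_M\big(Y(x)+X_f(x)\big)=0\qquad\text{for }x\in M .
\]
Outside the collars this is one equation for the number $f(x)$. On a collar it is, for each $(s,\varphi)$, a system of three equations for $(f_1,f_2,f_3)$. When $Y=Y'=\id$, it is solved by $f=0$, and its Jacobian with respect to $f$ is the identity. The implicit function theorem gives a unique small solution, which is small in $C^1$.

Let $x\in\gamma$. Consider the plane through $Y(x)$ parallel to the meridian plane of $x$. It meets the curve $Y'(\gamma)$ in exactly one point $Y(x)+X$ near $x$. By \eqref{three}, the numbers $f_j=X\cdot\nu_j$ solve the system at $s=0$. By uniqueness, $f\in\mathcal H$ and $Y+X_f$ maps $\gamma$ into $Y'(\gamma)$.

Thus $(Y')^{-1}\circ(Y+X_f):M\to\tilde M$ is $C^1$-close to the inclusion and maps each boundary circle into itself. It is therefore a diffeomorphism of $M$.
\end{proof}

Next we fix the parameter $a$ by finitely many integral conditions. The functionals $f\mapsto\sum_Ms_{i,M}\int_M\psi f$, with $i\ge1$ and $\psi\in C_c^\infty(\R^3)$, separate the points of $\mathcal H$. Since $a\mapsto\dot f_a$ is injective, we can choose finitely many pairs $(i_l,\psi_l)$ such that, with
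\[
\Psi_l(G)=\int_{G_{i_l}}\psi_l,\qquad\Psi_l'(f)=\sum_Ms_{i_l,M}\int_M\psi_lf,
\]
the map $a\mapsto\Psi'(\dot f_a)$ is a linear isomorphism. By \eqref{psi}, the smooth map $a\mapsto\Psi(E_a)$ is then a local diffeomorphism at $0$.

For $z=(\eps,f)$, let $W(z)$ be the broken field \eqref{broken} with $X=X_f$, and put $\|z\|^2=|\eps|^2+\|f\|_{H^1}^2$.

\begin{lemma}\label{coercive}
There are $c_0,C>0$ such that, for all $z$,
\[
Q(W(z))+C\big(|V'(W(z))|^2+|\Psi'(f)|^2\big)\ge c_0\|z\|^2 .
\]
\end{lemma}

\begin{proof}
Otherwise there are $z_h$ with $\|z_h\|=1$ such that $\limsup Q(W(z_h))\le0$, $V'(W(z_h))\to0$ and $\Psi'(f_h)\to0$. Pass to a weak limit $z=(\eps,f)$. By Proposition \ref{formula}, $Q(W(z))$ is the sum of $\int_\Sigma|\nabla f|^2$ and a weakly continuous form. Hence $Q(W(z))\le0$, while $V'(W(z))=0$ and $\Psi'(f)=0$.

By Proposition \ref{kernel}, $f=\dot f_a$ and $\eps=-\dot\eps(a)$ for some $a$. The condition $\Psi'(f)=0$ forces $a=0$, so $z=0$. But then $\int_\Sigma|\nabla f_h|^2\to1$, and so $Q(W(z_h))\to1$. This is a contradiction.
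\end{proof}

\begin{proof}[Proof of Proposition \ref{smooth}]
Since $G_h\to E$, there are $a_h\to0$ with $\Psi(E_{a_h})=\Psi(G_h)$. Lemma \ref{param} gives $f_h\to0$ in $C^1$ with $G_h=(Y_{a_h}+X_{f_h})(E)$. We now drop the index $h$, and set $z=(\eps(a),f)$ and $W=W(z)$. On each face,
\[
Y_a+X_f=\Theta_{M,a}+W_M,
\]
where $\Theta_{M,a}\to\id$ and $W_M\to0$ in $C^1$, and $\|W_M\|_{H^1}\le C\|z\|$.

By \eqref{sum}, \eqref{const} and \eqref{taylor}, the volume constraints give $V'(W)=o(\|z\|)$. By \eqref{psi} and the choice of $a$, also $\Psi'(f)=o(\|z\|)$. The same three formulas give
\begin{align*}
P(G)-P(E)&=\sum_M\big(J_M(\Theta_{M,a}+W_M)-J_M(\Theta_{M,a})\big)\\
&=\sum_MDJ_M(\Theta_{M,a})[W_M]+\tfrac12Q(W)+o(\|z\|^2).
\end{align*}

The linear term vanishes exactly. Indeed, the image of $\Theta_{M,a}$ is a face with the same angles $\theta$, and $\Theta_{M,a}$ is a rigid motion near each circle. So \eqref{first} applies to it, and the contribution of a circle $\gamma$ is
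\[
\sum_j\cos\theta_j\int_\gamma W_{M_j}\cdot\mathcal R(\omega_\gamma)e .
\]
The three integrals are equal, because the traces differ by constants and $\int_\gamma e=0$. The sum is therefore zero by \eqref{three}.

Lemma \ref{coercive} now yields $P(G)-P(E)\ge\frac14c_0\|z\|^2$ for large $h$. Finally, \eqref{L1} gives $\alpha(G)\le d(G,E_a)+|\eps(a)|\le C\|z\|$.
\end{proof}

\section{Proof of the minimality criterion}

\begin{proof}[Proof of Theorem \ref{criterion}]
Stability is the case $\eps=0$ of Proposition \ref{kernel}. For the inequality, set
\[
\mathcal F(G)=P(G)-c_1\alpha(G)^2,
\]
with $c_1$ from Proposition \ref{smooth}. Suppose that there are clusters $G_h'$ with the volumes of $E$ such that $d(G_h',E)\to0$ and $\mathcal F(G_h')<P(E)$.

\textsc{Step 1:} We select better competitors. Let $\mathcal K$ be the set of measurable partitions with the volumes of $E$ and at distance at most $1$ from $E$. It is complete for $d$, and $\mathcal F:\mathcal K\to\R\cup\{+\infty\}$ is lower semicontinuous and bounded below. Put $\Lambda=\Lambda_0+c_1+1$, with $\Lambda_0$ from Lemma \ref{calib}. Ekeland's variational principle \cite{Ek} gives $G_h\in\mathcal K$ such that
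\begin{gather}
\mathcal F(G_h)+\Lambda\,d(G_h,G_h')\le\mathcal F(G_h')<P(E),\label{ek1}\\
\mathcal F(G_h)\le\mathcal F(G)+\Lambda\,d(G,G_h)\qquad\text{for all }G\in\mathcal K.\label{ek2}
\end{gather}
Lemma \ref{calib} and the bound $\alpha\le d(\cdot,E)\le1$ give $\mathcal F(G_h)\ge P(E)-(\Lambda-1)\,d(G_h,E)$. Combining this with \eqref{ek1} and the triangle inequality, we get
\[
d(G_h,E)\le\Lambda\,d(G_h',E)\to0 .
\]
Moreover $P(G_h)\le P(E)+c_1$.

\textsc{Step 2:} The new competitors are regular. Since $\alpha$ is $1$-Lipschitz, \eqref{ek2} implies
\[
P(G_h)\le P(G)+(\Lambda+2c_1)\,d(G,G_h)\qquad\text{for all }G\in\mathcal K .
\]
Let $G'$ differ from $G_h$ only in a compact subset of a ball of radius $r_0$, and restore the volumes by Lemma \ref{fix}. If $r_0$ is small and $h$ is large, the resulting cluster lies in $\mathcal K$. Hence $P(G_h)\le P(G')+\Lambda'd(G_h,G')$, with $\Lambda'$ and $r_0$ independent of $h$.

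By Theorem \ref{LM}, $G_h=Y_h(E)$ with $Y_h\to\id$ in $C^1(\Sigma)$. Proposition \ref{smooth} then gives $\mathcal F(G_h)\ge P(E)$ for large $h$, which contradicts \eqref{ek1}.
\end{proof}

\section{Proof of the main theorem}

By Theorem \ref{criterion}, it is enough to construct round clusters with positive faces and, for (iii), to determine their flexes.

\begin{proof}[Proof of Theorem \ref{main}(i)]
The hyperbolic plane contains a regular heptagon with angles $2\pi/3$, because the Euclidean angle $5\pi/7$ is larger. Prolong each segment from the centre to a vertex into a geodesic ray starting at that vertex. The seven rays are disjoint, and each makes angles of $120^\circ$ with the two adjacent sides.

Place this figure in the upper half-plane so that $\infty$ is not an endpoint of any line containing a side or a ray. All sides and rays are then arcs of Euclidean circles centred on the boundary line. Rotate the half-plane about this line in $\R^3$. The sides sweep out seven spherical zones and the rays sweep out seven spherical caps. These faces meet at $120^\circ$ along seven circles, and they are positive by Lemma \ref{coaxial}.

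The heptagon sweeps out a solid torus. Of the seven regions around it, the one adjacent to $\infty$ gives the exterior, and the other six give bounded bubbles.
\end{proof}

The remaining examples are built by inserting thin chains of bubbles.

\begin{lemma}\label{chain}
Let $E$ be a round cluster with positive faces. Let $x,x'$ be interior points of spherical faces $M,M'$. Suppose that the open segment from $x$ to $x'$ lies in one chamber $\Omega$ and is perpendicular to both faces. Then a chain of bubbles, rotationally symmetric about the segment, can be inserted in an arbitrarily small neighbourhood of it, so that the new cluster is round and has positive faces. Topologically, a tubular neighbourhood of the segment is removed from $\Omega$, and the other old chambers are unchanged.
\end{lemma}

\begin{proof}
Take spheres $S_1,\dots,S_{n+1}$ centred on the line $xx'$. The first and last have radius $2\delta$, and the others have radius $\delta$. Place them so that consecutive members of the list $M,S_1,\dots,S_{n+1},M'$ meet in circles along which the remaining part of $\Omega$ has angle $120^\circ$.

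Then the centres of $S_1$ and $S_{n+1}$ lie at depth $\delta+O(\delta^2)$ behind $x$ and $x'$. The distances between consecutive centres are $\sqrt3\delta,\delta,\dots,\delta,\sqrt3\delta$. So the chain fits if
\[
|x-x'|=(n+2\sqrt3-4)\,\delta+O(\delta^2),
\]
where the error is continuous in $\delta$ and independent of $n$. For every large $n$ this equation has a solution $\delta=\delta_n$, and $\delta_n\to0$.

Keep the zone of each $S_j$ between its two circles, and remove the small caps cut out of $M$ and $M'$. Span each circle by the cap or disc that makes $120^\circ$ with the other two faces.

To see that the new faces meet only along these circles, magnify by $1/\delta$ at $x$. In the limit, $M$ is a horizontal plane with $\Omega$ above it. The circles have heights $0,\ \sqrt3-1,\ \sqrt3-\frac12,\ \sqrt3+\frac12,\dots$ and radii $\sqrt3,\ 1,\ \frac{\sqrt3}2,\ \frac{\sqrt3}2,\dots$. The first circle is spanned by a cap of radius $2$ lying below the plane. The second is spanned by a cap of radius $2$ that descends to height $2\sqrt3-3>0$ and stays within distance $1$ of the axis. The others are spanned by flat discs. This configuration is embedded. For small $\delta$, only $M$, the first circle and the first cap differ from it, and only slightly. The other end is treated in the same way.

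The new faces are positive by Lemma \ref{coaxial}. What remains of $M$ and $M'$ is positive by Lemma \ref{holes}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
By Fox's re-embedding theorem \cite{Fox}, $D$ is homeomorphic to the complement in $\mathbb S^3=\R^3\cup\{\infty\}$ of an open regular neighbourhood of a finite graph $\Gamma$. We may assume that $\Gamma$ has straight edges and lies in the open unit ball.

Start with the unit sphere and small spheres around the vertices of $\Gamma$. This is a round cluster with positive faces. Let $\Omega$ be the bubble between the unit sphere and the small spheres. Apply Lemma \ref{chain} successively along each edge of $\Gamma$. Then apply it once more along the radial segment that joins a vertex farthest from the origin to the unit sphere. This segment meets no edge of $\Gamma$ outside that vertex.

The complement of $\Omega$ in $\mathbb S^3$ is now a regular neighbourhood of $\Gamma$, with the exterior ball attached by one tube. This attachment does not change its isotopy class. Hence $\overline\Omega$ is homeomorphic to $D$.
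\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
We hang a toroidal bubble on a taut frame, in the manner of a tensegrity structure \cite{Co}.

A \emph{string} is a sequence of spherical faces in which consecutive faces share a circle and the centres lie on a line in strictly monotone order. In a flex, $g_\gamma$ moves the centres of all spherical faces at $\gamma$, so the distance between consecutive centres is preserved. Thus the distance between the two end centres of a string cannot increase. If these two centres stay in place, then so do all the centres and circles of the string.

The zones of a chain form a string when $\delta$ is small. The face $M$ of Lemma \ref{chain} may be added to this string if its centre lies behind $x$, and likewise for $M'$.

\textsc{Step 1:} The construction. Start with the unit sphere, with centre $p_0$, bounding a bubble $\Omega$. At each vertex of an inscribed regular tetrahedron, replace a small cap by a lens, that is, by two caps meeting the sphere at $120^\circ$. Take the four lenses congruent. The faces are positive by Lemmas \ref{coaxial} and \ref{holes}.

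Let $p_1,\dots,p_4$ be the centres of the four inner caps. They form a regular tetrahedron centred at $p_0$. Seen from $p_i$, the inner cap surrounds the direction of $p_0$ and has angular radius close to $60^\circ$. The segment $p_ip_j$ makes the angle $\arccos\sqrt{2/3}<36^\circ$ with this direction. So it crosses both inner caps perpendicularly at interior points, and between them it runs in $\Omega$. Insert chains along five of these six segments.

At the midpoint of the sixth segment place a small spherical bubble $T$. Insert a chain inside $T$, along the diameter lying on the segment. This turns $T$ into a solid torus. The two end caps of this chain bulge into $\Omega$. Their centres lie on the diameter, on opposite sides of the centre of $T$. Finally, join the pole of each end cap by a chain to the inner cap of the lens facing it.

The resulting cluster $E$ is round and has positive faces. Each pair $p_i,p_j$ with $1\le i<j\le4$ is joined by a string. For the sixth pair, this string passes through the two end caps and the outer face of $T$.

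\textsc{Step 2:} Every small flex is congruent to $E$. Let $p_i'$ be the new centres, and let $n_i$ be the unit vector in the direction of $p_i'-p_0'$. We have $|p_i'-p_0'|=|p_i-p_0|$ and $|p_i'-p_j'|\le|p_i-p_j|$. Hence $n_i\cdot n_j\ge-\frac13$.

Since the flex is small, there is a relation $\sum_i\mu_in_i=0$ with all $\mu_i>0$. Therefore
\[
0=\Big|\sum_i\mu_in_i\Big|^2\ge\sum_i\mu_i^2-\frac23\sum_{i<j}\mu_i\mu_j=\frac13\sum_{i<j}(\mu_i-\mu_j)^2\ge0 .
\]
Equality holds throughout, so $n_i\cdot n_j=-\frac13$ for all $i\ne j$. After an isometry, $p_i'=p_i$ for $i=0,\dots,4$.

The four circles on the unit sphere and the six strings then stay in place. In particular, so do the two end circles of the chain inside $T$. Hence the centres of its first and last zones stay in place, and so does that whole chain. All circles and faces are therefore unchanged.

Now take $a_0$ in \eqref{alpha} small enough for Step 2. Let $G$ have the volumes of $E$, with $d(E,G)\le\delta$ and $P(G)\le P(E)$. Theorem \ref{criterion} gives $\alpha(G)=0$. So $G$ is a small flex of $E$, and it is congruent to $E$.
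\end{proof}

\begin{thebibliography}{99}

\bibitem{AFM} \textsc{E. Acerbi, N. Fusco \& M. Morini}, \emph{Minimality via second variation for a nonlocal isoperimetric problem}. Comm. Math. Phys. \textbf{322} (2013), 515--557.

\bibitem{BdC} \textsc{J. L. Barbosa \& M. do Carmo}, \emph{Stability of hypersurfaces with constant mean curvature}. Math. Z. \textbf{185} (1984), 339--353.

\bibitem{CL} \textsc{M. Cicalese \& G. P. Leonardi}, \emph{A selection principle for the sharp quantitative isoperimetric inequality}. Arch. Ration. Mech. Anal. \textbf{206} (2012), 617--643.

\bibitem{CLM1} \textsc{M. Cicalese, G. P. Leonardi \& F. Maggi}, \emph{Improved convergence theorems for bubble clusters. I. The planar case}. Indiana Univ. Math. J. \textbf{65} (2016), 1979--2050.

\bibitem{CLM2} \textsc{M. Cicalese, G. P. Leonardi \& F. Maggi}, \emph{Sharp stability inequalities for planar double bubbles}. Interfaces Free Bound. \textbf{19} (2017); arXiv:1211.3698.

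\bibitem{Co} \textsc{R. Connelly}, \emph{Rigidity and energy}. Invent. Math. \textbf{66} (1982), 11--33.

\bibitem{De} \textsc{F. Delbary}, arXiv preprint on numerical examples of stable soap bubble clusters with multiple torus bubbles (cited from memory).

\bibitem{DGK} \textsc{D. Depner, H. Garcke \& Y. Kohsaka}, \emph{Mean curvature flow with triple junctions in higher space dimensions}. Arch. Ration. Mech. Anal. \textbf{211} (2014), 301--334.

\bibitem{Ek} \textsc{I. Ekeland}, \emph{On the variational principle}. J. Math. Anal. Appl. \textbf{47} (1974), 324--353.

\bibitem{FHLS} \textsc{J. Fischer, S. Hensel, T. Laux \& T. M. Simon}, \emph{Local minimizers of the interface length functional based on a concept of local paired calibrations}. arXiv:2212.11840.

\bibitem{Fox} \textsc{R. H. Fox}, \emph{On the imbedding of polyhedra in 3-space}. Ann. of Math. \textbf{49} (1948), 462--470.

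\bibitem{HMRR} \textsc{M. Hutchings, F. Morgan, M. Ritor\'e \& A. Ros}, \emph{Proof of the double bubble conjecture}. Ann. of Math. \textbf{155} (2002), 459--489.

\bibitem{JP} \textsc{V. Julin \& G. Pisante}, \emph{Minimality via second variation for microphase separation of diblock copolymer melts}. arXiv preprint (2013); J. Reine Angew. Math. \textbf{729} (2017).

\bibitem{LaM} \textsc{G. Lawlor \& F. Morgan}, \emph{Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms}. Pacific J. Math. \textbf{166} (1994), 55--83.

\bibitem{LM} \textsc{G. P. Leonardi \& F. Maggi}, \emph{Improved convergence theorems for bubble clusters. II. The three-dimensional case}. Indiana Univ. Math. J. \textbf{66} (2017), 559--608.

\bibitem{Ma} \textsc{F. Maggi}, \emph{Sets of finite perimeter and geometric variational problems}. Cambridge University Press, 2012.

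\bibitem{MN} \textsc{E. Milman \& J. Neeman}, \emph{The structure of isoperimetric bubbles on $\R^n$ and $\mathbb S^n$}. Acta Math. \textbf{234} (2025); arXiv:2205.09102.

\bibitem{MX} \textsc{E. Milman \& B. Xu}, \emph{Standard bubbles (and other M\"obius-flat partitions) on model spaces are stable}. arXiv:2504.11185.

\bibitem{SM} \textsc{J. M. Sullivan \& F. Morgan} (eds.), \emph{Open problems in soap bubble geometry}. Internat. J. Math. \textbf{7} (1996), 833--842.

\bibitem{Sul} \emph{Sullivan's multi-bubble isoperimetric conjecture and its spherical analogue}. Preprint, arXiv:2612.10723.

\bibitem{WCG} \textsc{D. Weaire, S. J. Cox \& F. Graner}, \emph{Uniqueness, stability and Hessian eigenvalues for two-dimensional bubble clusters}. Eur. Phys. J. E \textbf{7} (2002), 123--127.

\bibitem{Wh} \textsc{B. White}, \emph{A strong minimax property of nondegenerate minimal submanifolds}. J. Reine Angew. Math. \textbf{457} (1994), 203--218.

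\bibitem{Zh} \textsc{Y. Zhang}, \emph{Sharp quantitative stability of Euclidean double bubbles in all dimensions}. arXiv:2612.00655.

\end{thebibliography}
\end{document}
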